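\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\Prob}{{\mathbf P}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\lcal}{\mathcal L}
\newcommand{\rcal}{\mathcal R}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Si}{\Sigma}
\renewcommand{\d}{\partial}
\renewcommand{\phi}{\varphi}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title[Sharp overcrowding and undercrowding probabilities]
{Sharp overcrowding and undercrowding probabilities for random zeros on complex manifolds}
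\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shiffman, Zelditch and Zrebiec proved that the volume in a domain $U$ of the zero set of a Gaussian holomorphic section of $L^N$, over a compact K\"ahler manifold of dimension $m$, deviates from its mean by $\de N$ with probability at most $\exp(-C_{\de,U}N^{m+1})$. For Lipschitz domains we find the exact asymptotics of the logarithm of this probability for every sequence $\de_N\to0$ above the scale of the standard deviation. The answer involves only the area of $\d U$ and a universal convex function, which is quadratic at zero and cubic at infinity, with explicit constants. In particular, the best constant $C_{\de,U}$ is asymptotic to $\frac83\pi^{3-m}\de^3/\vol(\d U)^2$ as $\de\to0$. For arbitrary open sets we give an explicit bound, whose order is optimal for a class of domains with fractal boundaries.
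\end{abstract}

\maketitle

\section{Introduction}

In this article we compute the exponential rate at which overcrowding and undercrowding become unlikely for the zeros of random sections of high powers of a positive line bundle. Shiffman, Zelditch and Zrebiec \cite{SZZ} bounded the probability of deviations proportional to the mean. We obtain the exact rate for all smaller deviations that are large compared with the standard deviation, in every dimension.

We use the setting of \cite{SZZ}. Thus $(L,h)$ is a positive Hermitian holomorphic line bundle over a compact connected complex manifold $M$ of dimension $m$, and $M$ carries the K\"ahler form $\om_h=\frac i2\Theta_h$. The $L^2$ inner product defined by $h^N$ and $\om_h^m/m!$ determines a standard complex Gaussian measure $\ga_N$ on $H^0(M,L^N)$. For an open set $U\subset M$ and a section $s_N$ with zero set $Z_{s_N}$, put
$$D^U_N=\frac1N\vol_{2m-2}(Z_{s_N}\cap U)-\frac1N\,\E\vol_{2m-2}(Z_{s_N}\cap U).$$
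The subtracted term equals $\frac m\pi\vol_{2m}(U)+O(N^{-2})$. Theorem 1.1 of \cite{SZZ} says that if $\d U$ has measure zero and $\de>0$ is fixed, then
\begin{equation}\label{szz}
\ga_N\{|D^U_N|>\de\}\le e^{-C_{\de,U}N^{m+1}}\qquad\text{for }N\gg0,
\end{equation}
with an unspecified constant $C_{\de,U}>0$.

We call $U$ \emph{Lipschitz} if $\d U\ne\emptyset$ and, near each boundary point, $U$ is the region below a Lipschitz graph in some smooth coordinates. We write $|\d U|=\vol_{2m-1}(\d U)$ and
$$\nu_m=\frac{\pi^{m-5/2}}8\,\zeta\big(m+\tfrac12\big),\qquad \kappa_m=\frac83\,\pi^{3-m}.$$

\begin{theo}\label{main}
For each $m\ge1$ there is an even convex function $I_m:\R\to[0,\infty)$, satisfying
$$I_m(x)\sim\frac{x^2}{2\nu_m}\quad(x\to0),\qquad I_m(x)\sim\kappa_m|x|^3\quad(|x|\to\infty),$$
with the following property. For every $(L,h)\to M$ of dimension $m$, every Lipschitz $U\subset M$, every sequence $\de_N\to0$ with $N^{m/2+1/4}\de_N\to\infty$, and either choice of sign,
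$$\log\ga_N\{\pm D^U_N>\de_N\}\ \sim\ -N^{m-1/2}\,|\d U|\;I_m\!\left(\frac{\sqrt N\,\de_N}{|\d U|}\right).$$
In particular,
$$-\log\ga_N\{\pm D^U_N>\de_N\}\sim
\begin{cases}\dfrac{N^{m+1/2}\de_N^2}{2\nu_m|\d U|}&\text{if }\sqrt N\de_N\to0,\\[10pt]
\dfrac{\kappa_mN^{m+1}\de_N^3}{|\d U|^2}&\text{if }\sqrt N\de_N\to\infty.\end{cases}$$
\end{theo}

The standard deviation of $D^U_N$ has order $N^{-m/2-1/4}$, so the lower restriction on $\de_N$ is necessary. For $m=1$ the volume is the number $\mathcal N^U_N$ of zeros in $U$, and the theorem gives:

\begin{cor}\label{dim1}
Let $M$ be a compact Riemann surface and let $U$ be Lipschitz. Then
$$-\log\ga_N\{\pm(\mathcal N^U_N-\E\mathcal N^U_N)>N^\alpha\}\sim
\begin{cases}\dfrac{4\pi^{3/2}}{\zeta(3/2)|\d U|}\,N^{2\alpha-1/2},&\frac14<\alpha<\frac12,\\[9pt]
|\d U|\,I_1(1/|\d U|)\,N^{1/2},&\alpha=\frac12,\\[4pt]
\dfrac{8\pi^2}{3|\d U|^2}\,N^{3\alpha-1},&\frac12<\alpha<1.\end{cases}$$
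\end{cor}

Theorem \ref{main} also identifies the best constant in \eqref{szz} for small $\de$, and yields a form of \eqref{szz} that is uniform in $\de$.

\begin{cor}\label{const}
Let $U$ be Lipschitz.

{\rm(a)} Given $\ep>0$, for each sufficiently small fixed $\de>0$ and $N\gg0$,
$$\kappa_m-\ep\le-\frac{|\d U|^2}{\de^3N^{m+1}}\log\ga_N\{\pm D^U_N>\de\}\le\kappa_m+\ep.$$

{\rm(b)} There are constants $c,C,N_0>0$ such that for $N\ge N_0$,
\begin{align*}
\ga_N\{|D^U_N|>\de\}&\le2e^{-c(N^{m+1/2}\de^2+N^{m+1}\de^3)}&&\text{for all }\de>0,\\
\ga_N\{\pm D^U_N>\de\}&\ge c\,e^{-C(N^{m+1/2}\de^2+N^{m+1}\de^3)}&&\text{for }0<\de\le c.
\end{align*}
\end{cor}

Some regularity of $\d U$ is needed for the cubic law. Our second theorem describes what happens without it. Let $w(\rho)$ be the volume of the $\rho$-neighborhood of $\d U$. We say that $U$ satisfies the \emph{corkscrew condition} if there is $\alpha>0$ such that every ball of radius $\rho<\alpha$ centered on $\d U$ contains a ball of radius $\alpha\rho$ lying in $U$ and another lying in $M\sm\overline U$.

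\begin{theo}\label{rough}
There are $c,C,N_0>0$, depending only on $(M,L,h)$, such that for every open set $U$,
$$\ga_N\{|D^U_N|>Cw(\rho)\}\le e^{-N^{m+1}\rho^2w(\rho)}\qquad(N\ge N_0,\ N^{-1/2}\le\rho\le c).$$
If $\d U\neq\emptyset$ and $U$ satisfies the corkscrew condition, then there are $c',C'>0$ such that
$$\ga_N\{\pm D^U_N>c'w(\rho)\}\ge e^{-C'N^{m+1}\rho^2w(\rho)}\qquad(C'N^{-1/2}\le\rho\le c').$$
\end{theo}

For example, if $U$ is a corkscrew domain with $w(\rho)\asymp\rho^\beta$, then the best constant in \eqref{szz} has order $\de^{1+2/\beta}$ as $\de\to0$.

We next compare these results with earlier work. A transition from a quadratic to a cubic law was discovered by Jancovici, Lebowitz and Manificat \cite{JLM} for charge fluctuations in Coulomb gases. For the number of zeros of the Gaussian entire function in a disk of radius $R$ in $\C$, Nazarov, Sodin and Volberg \cite{NSV}, following \cite{ST,Kr}, proved that a deviation $R^\alpha$ has probability $\exp(-R^{2\alpha-1+o(1)})$ for $\frac12<\alpha\le1$ and $\exp(-R^{3\alpha-2+o(1)})$ for $1\le\alpha\le2$. Ghosh and Nishry \cite{GN} found the exact constants for disks at $\alpha=2$ and in the upper part of the range $1<\alpha<2$. Tsirelson \cite{Ts} obtained moderate deviations for smooth statistics of the same zeros. These works, all in the plane, are the closest to ours.

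On compact manifolds, exact rates have been found for deviations of a fixed size: see \cite{ZZ,DGW,WX} for Riemann surfaces, and \cite{Zh} for holes in polydiscs for $\operatorname{SU}(m+1)$ polynomials. At the other end of the range, the variance of $D^U_N$ was computed by Shiffman and Zelditch \cite{SZvar}, where the constant $\nu_m$ appears. Guo \cite{Gu} recently proved the central limit theorem, in every codimension. Theorem \ref{main} covers the range between these two scales, and it shows that the answer does not depend on the shape of $U$ or on the geometry of $M$.

Our proof starts from the fact that $D^U_N$ is essentially the flux of $\nabla\log|s_N|^2$ through $\d U$. When $\sqrt N\de_N\to\infty$, the cheapest way to create this flux is to make $|s_N|$ very small in a collar of $\d U$, with an explicit profile. The lower bound then comes from a change of Hermitian metric. For the upper bound we sample $s_N$ at the points of a determinantal process confined to the collar (Lemma \ref{dpp}). Gram determinants and determinantal processes were used on the whole manifold in \cite{BB,Be}. Confining the process is what allows $\sqrt N\de_N$ to tend to infinity arbitrarily slowly.

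When $\sqrt N\de_N$ is bounded, we write $s_N$ as a projection of white noise, as Tsirelson \cite{Ts} did in the plane, and we cut the noise into independent pieces. The main point is that this changes the flux very little, even at the level of exponential moments (Lemma \ref{local}).

Three matters are left open here. The function $I_m$ is obtained as the Legendre transform of a limiting free energy, and we have no closed formula for it. For fixed $\de$ we determine the best constant in \eqref{szz} only asymptotically as $\de\to0$. Finally, we do not treat simultaneous zeros of several sections.

\section{Background}\label{background}

\subsection{Rescaling}
From now on, all distances, volumes, gradients and Laplacians refer to the dilated K\"ahler form $\om=N\om_h$. We write $dV=\om^m/m!$, $dv=\pi^{-m}dV$ and $|s|=|s|_{h^N}$. The ball of radius $r$ about $p$ is $B(p,r)$, and $E^{[r]}$ is the open $r$-neighborhood of a set $E$. Positive constants $c,C$ do not depend on $N$, and $N$ is always taken sufficiently large. We have $V(B(p,r))\le Cr^{2m}$ for all $r$, and $V(B(p,r))\ge cr^{2m}$ for $r\le c\sqrt N$.

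Each unitary frame of $T_pM$ gives holomorphic coordinates $z$ centered at $p$, defined for $|z|<c\sqrt N$, and a holomorphic frame of $L^N$ of squared norm $e^{-\Phi}$, where
$$\Phi=|z|^2+O(|z|^3/\sqrt N),\qquad D^3\Phi=O(1/\sqrt N),$$
uniformly in the choices. (Dilate preferred coordinates and frames by $\sqrt N$, as in \cite{SZsym}.) We call these data a \emph{chart}. In a chart the metric is Euclidean up to $O(|z|/\sqrt N)$. We write $z=(t,y)$ with $z_1=t+iy_1$ and $y\in\R^{2m-1}$, and $dx$ for Lebesgue measure. A \emph{box} of side $a$ is the cube $Q_a=(-a/2,a/2)^{2m}$ in a chart.

Let $\mu_s$ be the $(2m-2)$-dimensional volume measure on $Z_s$. The Poincar\'e--Lelong formula gives
\begin{equation}\label{PL}
4\pi\mu_s=\Delta u+4m\,dV,\qquad u=\log|s|^2 .
\end{equation}
We study the random variable
$$X=\mu_s(U)-\frac m\pi V(U),\qquad\text{for which}\quad X-\E X=N^mD^U_N .$$

\subsection{The Szeg\H o kernel and white noise}
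Let $\Pi(z,w)$ be the reproducing kernel of $H^0(M,L^N)$ for the norm $\|s\|^2=\int|s|^2dv$. Multiplying $s_N$ by a constant, we may assume that our random section $s$ has covariance $\Pi$. We use three known facts. First, $\Pi(z,z)=1+O(1/N)$, with the same bound for the derivatives of $\Pi(z,z)-1$ in the undilated metric \cite{Ze}. Hence
\begin{equation}\label{mean}
\E X=\frac1{4\pi}\int_U\Delta\log\Pi(z,z)\,dV=O(N^{m-2}).
\end{equation}
Second, in the frame of a chart, $\Pi(z,w)\to e^{z\cdot\bar w}$ locally uniformly, and uniformly in the chart \cite{BSZ,SZsym}. Third, by \cite{MM},
\begin{equation}\label{decay}
|\Pi(z,w)|+|\nabla_z\Pi(z,w)|\le Ce^{-c\dist(z,w)} .
\end{equation}

Let $\xi$ be complex white noise on $L^2(M,L^N;dv)$. For a Borel set $D\subset M$, put $s^D=\sum_j\langle\xi,1_DS_j\rangle S_j$, where $\{S_j\}$ is an orthonormal basis of $H^0(M,L^N)$. These are jointly Gaussian holomorphic sections, with
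$$\E\,s^D(z)\otimes\overline{s^{D'}(w)}=\int_{D\cap D'}\Pi(z,x)\Pi(x,w)\,dv(x).$$
We take $s=s^M$. Then $s-s^D=s^{M\sm D}$, and disjoint sets give independent sections. Part (i) of the next lemma is a variant of the almost independence estimate in \cite[\S3.2]{SZZ}.

\begin{lem}\label{cov}
There is $k_0$ with the following property. Let $z_1,\dots,z_n$ be $k_0$-separated, and let $D_j\supset B(z_j,k)$ with $k\ge k_0$. Then, in unitary frames:

{\rm(i)} the covariance matrix of $(s^{D_j}(z_j))_j$ has spectrum in $[\frac12,2]$;

{\rm(ii)} if one component of each $\nabla s^{D_j}(z_j)$ is chosen, their covariance matrix has norm at most $C$;

{\rm(iii)} if for each $j$ we choose $s^{M\sm D_j}(z_j)$ or a component of $\nabla s^{M\sm D_j}(z_j)$, their covariance matrix has norm at most $Ce^{-ck}$.
\end{lem}

\begin{proof}
By \eqref{decay}, the $(i,j)$ entry of each matrix is bounded by
$$C\int e^{-c\dist(z_i,x)-c\dist(x,z_j)}dv(x)\le Ce^{-c'\dist(z_i,z_j)}.$$
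In (iii) the integral is restricted to $\dist(z_i,x)\ge k$, which gains a factor $e^{-c'k}$. The off-diagonal row sums are as small as we like when $k_0$ is large, and the diagonal entries in (i) are $\Pi(z_j,z_j)-O(e^{-ck})$.
\end{proof}

\subsection{Lipschitz boundaries}
Write $\Si=\d U$. When $U$ is Lipschitz, let $\sigma$ be surface measure on $\Si$, let $\mathbf n$ be the outward normal, and put
$$A=\sigma(\Si)=N^{m-1/2}|\d U|.$$
Then $\sigma(B(p,r))\asymp r^{2m-1}$ for $p\in\Si$ and $r\le c\sqrt N$. Covering by balls, we get
\begin{equation}\label{mink}
V(S^{[10r]})\le Cr\,\sigma(S^{[r]})\qquad(S\subset\Si,\ r\le c\sqrt N).
\end{equation}

\begin{lem}\label{tile}
Let $U$ be Lipschitz and $a=a_N=o(\sqrt N)$. There are $\eta_N\to0$ and disjoint boxes $Q^1,\dots,Q^J$ of side $a$, with $Ja^{2m-1}\sim A$, such that in each box
$$\{t<-\eta_Na\}\subset U\subset\{t<\eta_Na\}.$$
If $Q^j_b$ is the concentric box of side $b\in[a/2,a]$, then $\sigma(\Si\sm\bigcup_jQ^j_b)\le C(1-b/a)A+o(A)$.
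\end{lem}

\begin{proof}
Work in the undilated metric, where the side is $\rho=a/\sqrt N\to0$. Fix a small $\eta>0$. By the theorems of Rademacher, Egorov and Lusin, there is a compact subset of $\Si$, omitting area at most $\eta$, on which $\mathbf n$ is continuous and $\Si$ is uniformly differentiable. After discarding a further area $\eta$, we may split this set into finitely many disjoint small compact pieces. Each piece lies in a chart where the metric is $\eta$-close to the Euclidean one and $\mathbf n$ is $\eta$-close to $\d_t$ on the piece. If the pieces are small enough, the projection $(t,y)\mapsto y$ is $(1+C\eta)$-bi-Lipschitz on each of them.

Take a grid of mesh $(1+C\eta)\rho$ in the $y$-space. For each grid cube meeting the projection of a piece, choose a point of the piece above it. Center a box of side $\rho$ above the center of the cube, at the height of that point, using a unitary frame $C\eta$-close to the coordinate frame. For small $\rho$ these boxes are disjoint, they satisfy the inclusions with $C\eta$ in place of $\eta_N$, and there are at least $(|\d U|-C\eta)\rho^{1-2m}$ of them. Now let $\eta\to0$ slowly.

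Returning to the dilated metric, $\Si\cap Q^j_b$ projects onto a cube of side $b$, so $\sigma(Q^j_b)\ge(1-o(1))b^{2m-1}$. This gives the upper bound for $J$ and the last assertion.
\end{proof}

\section{Large deviations of the logarithmic modulus}\label{s-log}

\subsection{Exponential moments}
Let $(\zeta_1,\dots,\zeta_n)$ be a centered complex Gaussian vector with covariance matrix $\Gamma>0$. For $0<\beta<1$ and $p>0$,
\begin{equation}\label{gauss}
\E\prod_j|\zeta_j|^{-2\beta}\le C_\beta^n(\det\Gamma)^{-\beta},\qquad
\E\prod_j|\zeta_j|^p\le\big(C_p\|\Gamma\|^{p/2}\big)^n .
\end{equation}
For the first inequality, condition successively. The conditional variances have product $\det\Gamma$, and for a standard Gaussian $\zeta$ the moment $\E|a+\zeta|^{-2\beta}$ is largest at $a=0$. The second inequality, which does not require $\Gamma$ to be invertible, follows from $\E\exp(\sum|\zeta_j|^2/2\|\Gamma\|)\le2^n$.

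\begin{lem}\label{logint}
Let $E_i$ be finitely many Borel sets, with each point in at most $C_0$ of them, and let $D_i\supset E_i^{[k_0]}$. Then, with constants depending only on $C_0$ and $(M,L,h)$,
$$\log\E\exp\Big(c\sum_i\int_{E_i}\big|\log|s^{D_i}|^2\big|\,dV\Big)\le C\sum_iV(E_i).$$
Moreover, for every $\la>0$ and every Borel set $E$,
\begin{equation}\label{plus}
\log\E\exp\Big(\la\int_Eu^+dV\Big)\le C_\la V(E).
\end{equation}
\end{lem}

\begin{proof}
Partition $M$ into cells of diameter at most $1$. Color them with a bounded number of colors, so that cells of one color are $k_0$-separated. By H\"older's inequality it suffices to treat one color.

For a cell $P$, let $a_P=C_1^{-1}\sum_iV(E_i\cap P)$, with $C_1$ chosen so that $a_P\le1$. Independently in each $P$, choose a pair $(i,z)$ with $z\in E_i\cap P$, according to normalized volume, and put $\zeta_P=s^{D_i}(z)$. Denote the average over these choices by $\E'$. By Jensen's inequality,
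$$\exp\Big(\frac1{4C_1}\sum_{P,i}\int_{E_i\cap P}\big|\log|s^{D_i}|^2\big|\,dV\Big)
\le\E'\prod_P\Big(1+a_P\big(|\zeta_P|^{1/2}+|\zeta_P|^{-1/2}\big)\Big).$$
Expand the product, and use the Cauchy--Schwarz inequality, Lemma \ref{cov}(i) and \eqref{gauss}. The expectation is then at most $\prod(1+Ca_P)$, which proves the first claim.

For \eqref{plus}, note that $\la\pi^mu^+\le\frac12|s|^2+C_\la$. The form $\int_E|s|^2dv$ has eigenvalues in $[0,1]$ and trace $\int_E\Pi(z,z)\,dv$. Hence $\log\E\exp(\frac12\int_E|s|^2dv)\le CV(E)$.
\end{proof}

For $1\le r\le c\sqrt N$ and any nonzero holomorphic section $s$, define
$$\rcal_r(E,s)=\int_{E^{[10r]}}\big(1+r^{-2}|u|\big)\,dV .$$
A subharmonic function $f$ on $\{|z|<3r\}$ satisfies $\int_{|z|<2r}(\Delta f+r^{-1}|\nabla f|)\le Cr^{-2}\int_{|z|<3r}|f|$, by the Riesz decomposition. Apply this to the plurisubharmonic function $u+\Phi$ in charts, and cover by balls of radius $r$. We obtain the deterministic estimate
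\begin{equation}\label{det}
\mu_s(E^{[5r]})+r^{-1}\int_{E^{[5r]}}|\nabla u|\,dV\le C\rcal_r(E,s).
\end{equation}
For the random section $s$ and Lipschitz $U$, Lemma \ref{logint} and \eqref{mink} give
\begin{equation}\label{crude}
\log\E\exp\big(cr^2\rcal_r(S,s)\big)\le Cr^3\sigma(S^{[r]})\qquad(S\subset\Si).
\end{equation}

\subsection{Two ways to control the volume}
Let $U$ be any open set. Take a smooth partition of unity subordinate to balls of diameter less than $r$, with second derivatives $O(r^{-2})$ and bounded overlap. Let $\psi_r^-$ be the sum of the terms whose balls lie in $U$, and $\psi^+_r$ the sum of those whose balls meet $U$. Then $\psi_r^-\le1_U\le\psi_r^+$, with equality off $\Si^{[r]}$, and $|\Delta\psi_r^\pm|\le Cr^{-2}1_{\Si^{[r]}}$. By \eqref{PL},
\begin{equation}\label{sandwich}
\frac1{4\pi}\int u\,\Delta\psi^-_r\,dV-\frac m\pi V(\Si^{[r]})\le X\le\frac1{4\pi}\int u\,\Delta\psi^+_r\,dV+\frac m\pi V(\Si^{[r]}).
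\end{equation}

Now let $U$ be Lipschitz. For a Lipschitz function $\theta$, define the weighted flux
$$Y(\theta,s)=\frac1{4\pi}\int_\Si\theta\,\d_{\mathbf n}u\,d\sigma .$$

\begin{lem}\label{flux}
Let $D\supset(\supp\theta)^{[k_0]}$ and $u=\log|s^D|^2$. Almost surely,
\begin{equation}\label{green}
Y(\theta,s^D)=\int_U\theta\,\Big(d\mu_{s^D}-\frac m\pi dV\Big)+\frac1{4\pi}\int_U\nabla\theta\cdot\nabla u\,dV .
\end{equation}
In particular $X=Y(1,s)$. If $|\theta|+r|\nabla\theta|\le C$, then
\begin{equation}\label{Ybound}
|Y(\theta,s^D)|\le C\rcal_r(\Si\cap\supp\theta,s^D).
\end{equation}
\end{lem}

\begin{proof}
Put $u_\ep=\log(|s^D|^2+\ep)$. Then $|\nabla u_\ep|\le|\nabla u|$, and
\begin{equation}\label{reg}
|\nabla u-\nabla u_\ep|\le2\ep^{1/4}|\nabla s^D|\,|s^D|^{-3/2}.
\end{equation}
By Lemma \ref{cov} and H\"older's inequality, $|\nabla u|$ and $|\nabla s^D||s^D|^{-3/2}$ have bounded expectations on $\supp\theta$. Thus $\theta\nabla u\in L^1(\sigma)$ almost surely. Since $\E\mu_{s^D}$ is smooth near $\supp\theta$, we also have $\mu_{s^D}(\Si\cap\supp\theta)=0$ almost surely.

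The measures $\Delta u_\ep+4m\,dV$ are positive, because $u_\ep+\Phi$ is plurisubharmonic, and they converge weakly to $4\pi\mu_{s^D}$. So \eqref{green} follows from the divergence theorem for $\theta\nabla u_\ep$, on letting $\ep\to0$. For \eqref{Ybound}, multiply $\theta$ by $(1-\dist(\cdot,\Si\cap\supp\theta)/r)^+$, which does not change $Y$, and use \eqref{det}.
\end{proof}

Taking $r$ large but fixed in \eqref{crude} and \eqref{Ybound}, we find
\begin{equation}\label{allmom}
\log\E e^{\la|X|}\le C_\la A\qquad\text{for every }\la>0.
\end{equation}

\section{Deviations above the surface order}\label{s-cubic}

Throughout this section, $\ell=\ell_N\to\infty$ and $\ell=o(\sqrt N)$. Our goal is:

\begin{prop}\label{cubic}
If $U$ is Lipschitz, then $\ \log\Prob\{X>\ell A/\pi\}\sim-\frac83\pi^{-m}\ell^3A$.
\end{prop}

\subsection{Weighted ensembles}
Fix $a_0>0$ and finitely many functions $F\in C_c^\infty(Q_{a_0})$ such that $F\le0$ and the matrix $I+(F_{j\bar k})$ is everywhere positive definite. A \emph{box weight} is a function $\phi=\phi_N$ which has the form $\ell^2F(z/\ell)$ in each of a family of disjoint boxes of side $a_0\ell$, and vanishes elsewhere.

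Put $\|s\|_\phi^2=\int|s|^2e^{-\phi}dv$. Choose a basis $\{e_j\}$ of $H^0(M,L^N)$ which is orthonormal for $\|\cdot\|_\phi$ and orthogonal for $\|\cdot\|$. Then $\|e_j\|^2=e^{-a_j}$ with $a_j\ge0$. Define
$$\Pi_\phi(z)=\sum_j|e_j(z)|^2e^{-\phi(z)},\qquad
|\Pi_\phi(z,w)|^2=\Big|\sum_je_j(z)\otimes\overline{e_j(w)}\Big|^2e^{-\phi(z)-\phi(w)}.$$
Differentiating the Gram determinant of $\|\cdot\|_{\tau\phi}$ in $\tau$, as in \cite{BB}, gives
\begin{equation}\label{L}
\lcal:=\sum_ja_j=\int_0^1\!\!\int_M|\phi|\,\Pi_{\tau\phi}\,dv\,d\tau .
\end{equation}
The next lemma follows by a standard argument (cf.\ \cite{Bn}). We include it because the weight varies with $N$.

\begin{lem}\label{berg}
Uniformly in $z\in M$ and $\tau\in[0,1]$, we have $\Pi_{\tau\phi}(z)=\det(I+\tau F_{j\bar k}(z/\ell))+o(1)$, where $F=0$ outside the boxes. If $R_N\to\infty$, then $\int_{M\sm B(z,R_N)}|\Pi_\phi(z,w)|^2dv(w)\to0$ uniformly in $z$.
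\end{lem}

\begin{proof}
The third derivatives of $\Phi+\tau\phi$ tend to zero. Hence, after a holomorphic change of frame, the total weight at $z+w$ is $H(w)+o(1)$ for bounded $w$, where $H$ is the Hermitian form with matrix $I+\tau F_{j\bar k}(z/\ell)$. These forms lie in a compact set of positive forms. The sub-mean value inequality on ellipsoids gives, for holomorphic $s$,
\begin{equation}\label{submean}
|s(z)|^2e^{-\tau\phi(z)}\le(\det H+\ep_R+o(1))\int_{\{H<R\}}|s|^2e^{-\tau\phi}dv ,
\end{equation}
where $\ep_R\to0$ as $R\to\infty$. This is the upper bound for $\Pi_{\tau\phi}$.

For the lower bound, multiply the frame by a cutoff that equals $1$ on $\{H<R\}$ and vanishes off $\{H<2R\}$. The resulting section has squared norm $1/\det H+\ep_R+o(1)$, and its $\bar\d$ has squared norm $\ep_R+o(1)$. The curvature of $h^Ne^{-\tau\phi}$ is at least $c\,\om$, and the Ricci curvature of $\om$ is $O(1/N)$. So H\"ormander's estimate corrects the section to a holomorphic one by a term of squared norm $\ep_R+o(1)$. By \eqref{submean}, the correction is equally small at $z$. This proves the first claim.

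Finally, apply \eqref{submean} with $\tau=1$ to the reproducing section at $z$. It shows that $\{H<R\}$ carries all but $\ep_R+o(1)$ of the integral $\int|\Pi_\phi(z,w)|^2dv(w)=\Pi_\phi(z)$.
\end{proof}

\begin{lem}\label{tilt}
For any open set $U$ and any box weight $\phi$, there is a constant $C$, depending only on $(M,L,h)$ and the functions $F$, such that
$$\Prob\Big\{X\ge\frac1{4\pi}\int_U\Delta\phi\,dV-CV(\Si^{[1]})\Big\}\ge\tfrac12e^{-\lcal}.$$
\end{lem}

\begin{proof}
Let $\Prob_\phi$ be the Gaussian measure defined by $\|\cdot\|_\phi$. Then $d\Prob/d\Prob_\phi=e^{-\lcal}e^{\|s\|_\phi^2-\|s\|^2}\ge e^{-\lcal}$. Under $\Prob_\phi$, the variable $|s(z)|^2e^{-\phi(z)}/\Pi_\phi(z)$ is a standard exponential, so $\E_\phi|u(z)-\phi(z)|\le C$. By Markov's inequality, $|\int(u-\phi)\Delta\psi_1^-dV|\le CV(\Si^{[1]})$ with $\Prob_\phi$-probability at least $\frac12$. Since $\Delta\phi$ is bounded,
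$$\int\phi\,\Delta\psi_1^-dV=\int\psi_1^-\Delta\phi\,dV=\int_U\Delta\phi\,dV+O(V(\Si^{[1]})).$$
Now use \eqref{sandwich} with $r=1$.
\end{proof}

The following converse is the main step of the upper bound.

\begin{lem}\label{dpp}
Let $\phi$ be a box weight and $\Omega=\{\phi<0\}$. There is a function $b$, vanishing off $\Omega$, with $0\le b\le2\Pi_\phi$ and such that:

{\rm(i)} for each $\ep>0$, $b=\Pi_\phi+o(1)$ uniformly on $\{\phi\le-\ep\ell^2\}$;

{\rm(ii)} for $0<\beta<1$,
$$\log\E\exp\Big(-\beta\int b\,u\,dv\Big)\le\beta\Big(\int b\,|\phi|\,dv-\lcal\Big)+C_\beta\,v(\Omega).$$
\end{lem}

\begin{proof}
Let $\mathcal J=\{j:a_j\ge1\}$ and $n=\#\mathcal J$. Since $\sum(1-e^{-a_j})=\int(1-e^\phi)\Pi_\phi\,dv\le Cv(\Omega)$, we have
\begin{equation}\label{count}
n+\sum_{j\notin\mathcal J}a_j\le Cv(\Omega).
\end{equation}
The sections $\tilde e_j=(1-e^{-a_j})^{-1/2}e_j$, $j\in\mathcal J$, are orthonormal for the measure $(e^{-\phi}-1)\,dv$, which is carried by $\Omega$. Put
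$$b=(e^{-\phi}-1)\sum_{j\in\mathcal J}|\tilde e_j|^2 .$$
Clearly $b\le2\Pi_\phi$. Comparing the coefficients of $|e_j(z)|^2$, we get
$$|b-(1-e^\phi)\Pi_\phi|(z)\le\sum_je^{1-a_j}|e_j(z)|^2e^{-\phi(z)}=e\int|\Pi_\phi(z,w)|^2e^{\phi(w)}dv(w).$$
As $|\nabla\phi|\le C\ell$, Lemma \ref{berg} now gives (i).

If $n=0$, then (ii) follows from \eqref{count}. Otherwise, consider the probability density
$$p(z_1,\dots,z_n)=\frac1{n!}\,\big|\det\big(\tilde e_j(z_i)\big)\big|^2\prod_i\big(e^{-\phi(z_i)}-1\big)$$
with respect to $dv^{\otimes n}$ on $\Omega^n$. Its marginals are $b/n$. Write $\E_p$ for the associated average, and $\Gamma$ for the covariance matrix of $(s(z_i))_i$. We have $s=\sum c_je^{a_j/2}e_j$ with independent standard Gaussians $c_j$. Dropping the terms $j\notin\mathcal J$ decreases $\Gamma$, so
$$\det\Gamma\ge\big|\det(\tilde e_j(z_i))\big|^2\prod_{j\in\mathcal J}(e^{a_j}-1)\ge n!\,p\;e^{\sum\phi(z_i)}\prod_{j\in\mathcal J}e^{a_j-1}.$$
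Jensen's inequality gives $\E_p\log p\ge-n\log v(\Omega)$. Therefore
$$\E_p\log(n!\,p)\ge n\log\frac n{v(\Omega)}-n\ge-v(\Omega).$$
Together with \eqref{count}, this yields
\begin{equation}\label{logdet}
\E_p\log\det\Gamma\ge\lcal-\int b\,|\phi|\,dv-Cv(\Omega).
\end{equation}
By Jensen's inequality again,
$$\exp\Big(-\beta\int b\,u\,dv+\beta\,\E_p\log\det\Gamma\Big)\le\E_p\Big[(\det\Gamma)^\beta\prod_i|s(z_i)|^{-2\beta}\Big].$$
By \eqref{gauss}, the right side has expectation at most $C_\beta^n$. Now \eqref{count} and \eqref{logdet} give (ii).
\end{proof}

\subsection{The optimal profile}
Let $U$ be Lipschitz. The profile we need is
$$f_0(t)=-2\big((1-|t|)^+\big)^2,\qquad f_0''=8\de_0-4\cdot1_{(-1,1)},\qquad\int|f_0|=\frac18\int f_0'^2=\frac43 .$$
Fix $0<\eta<\frac1{10}$. Let $g\ge0$ be smooth with integral $1$. We take $g$ supported in $(\eta,2\eta)$ for the upper bound, and in $(-2\eta,-\eta)$ for the lower bound. Put $f=(1-\eta)f_0*g$. Then $f\le0$ and
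\begin{equation}\label{f}
1+\tfrac14f''\ge\eta+2(1-\eta)g,\qquad\int|f|\le\frac43,\qquad\frac18\int f'^2\le\frac43 .
\end{equation}

Fix a large $K$, put $r=K\ell$ and $a=K^3\ell$, and take the boxes of Lemma \ref{tile}. Choose smooth cutoffs $\Theta(y),\widetilde\Theta(y)$, with values in $[0,1]$ and $j$-th derivatives $O(r^{-j})$, as follows. The function $\widetilde\Theta$ equals $1$ for $\|y\|_\infty\le a/2-2r$ and $0$ for $\|y\|_\infty\ge a/2-r$. The function $\Theta$ is defined in the same way with $4r$ and $3r$. Both are dilates by $\ell$ of functions depending only on $K$. In each box set
$$\phi=\ell^2\,\widetilde\Theta(y)f(t/\ell).$$
Up to $O_\eta(1/K)$, the only nonzero entry of the complex Hessian of $\phi$ is $\phi_{1\bar1}=\frac14\widetilde\Theta f''(t/\ell)$. So for large $K$, $\phi$ is a box weight, and
$$\Pi_{\tau\phi}=1+\tfrac\tau4\widetilde\Theta f''(t/\ell)+O_\eta(1/K)+o(1).$$
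We have $\widetilde\Theta=1$ except on a proportion $O(K^{-2})$ of each box. Thus \eqref{L}, \eqref{f}, Lemma \ref{dpp}(i) and the identity $\int|f|f''=\int f'^2$ give
\begin{align}
\lcal&\le\big(\tfrac83+O_\eta(1/K)+o(1)\big)\pi^{-m}\ell^3A,\label{cost}\\
\int b\,|\phi|\,dv-\lcal&\le\big(\tfrac43+O_\eta(1/K)+o(1)\big)\pi^{-m}\ell^3A.\label{dual}
\end{align}
Also $\Omega\subset\Si^{[3\ell]}$, so that $v(\Omega)\le C\ell A$.

\subsection{Upper bound estimate}
In this subsection, constants written $C$ do not depend on $\eta$ or $K$. Put
$$S=\Si\sm\bigcup_jQ^j_{a-10r},\qquad\rcal=\rcal_r(S,s),\qquad\rcal'=\rcal_\ell(\Si,s).$$
In the $j$-th box let $\Theta^j$ be the product of $\Theta(y)$ and a cutoff in $t$ which equals $1$ for $|t|\le r$ and $0$ for $|t|\ge2r$. By Lemma \ref{flux},
$$X\le\sum_jY(\Theta^j,s)+C\rcal .$$

Define
$$\chi_0=1_{(-\infty,0)}*g,\qquad\psi_0=\min\big(1,(1-t)^+\big)*g .$$
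Then $\psi_0\ge\chi_0$, $\int(\psi_0-\chi_0)=\frac12$, and $\psi_0''(t)=g(t-1)-g(t)$. Put $\chi=\chi_0(t/\ell)$ and $\psi=\psi_0(t/\ell)$. In each box, $\chi\ge1_U$, and the two functions differ only for $|t|\le2\eta\ell$.

We replace $1_U$ by $\chi$ in \eqref{green}, use $\mu_s\ge0$, and integrate by parts. This gives
$$4\pi Y(\Theta^j,s)\le-\int\Theta\,\nabla\chi\cdot\nabla u\,dV+C\eta\ell a^{2m-1}+C\mathcal E_j,\qquad
\mathcal E_j=\int_{|t|\le2\ell}|\nabla\Theta||\nabla u|\,dV .$$
By \eqref{det}, $\sum\mathcal E_j\le C\rcal$. Also by \eqref{det}, replacing the first integral by $\int\Theta\chi'\d_tu\,dx$ causes an error $o(1)\rcal'$ after summation over the boxes.

Since $u+\Phi$ is plurisubharmonic, $(\d_t^2+\d_{y_1}^2)u\ge-4-o(1)$ in each box. Testing this inequality against $\Theta(\psi-\chi)\ge0$, we obtain
$$-\int\Theta\chi'\d_tu\,dx\le\int\Theta\psi''u\,dx+(2+o(1))\ell a^{2m-1}+C\mathcal E_j .$$
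Summing over the boxes,
\begin{equation}\label{step}
4\pi X\le(2+C\eta)\ell A+\ell^{-2}\sum_j\int_{Q^j}\Theta\,\big[g(t/\ell-1)-g(t/\ell)\big]u\,dx+C\rcal+o(1)\rcal' .
\end{equation}

On the support of $\Theta g(t/\ell)$ we have $\widetilde\Theta=1$ and $\phi\le-c\ell^2$. There, Lemmas \ref{berg} and \ref{dpp}(i) give $b=1+\frac14f''(t/\ell)+o(1)$. So by \eqref{f},
$$b\,dV\ge2(1-2\eta)\,\Theta g(t/\ell)\,dx .$$
Splitting $u$ into its positive and negative parts in \eqref{step}, we conclude that
\begin{equation}\label{key}
4\pi X\le(2+C\eta)\ell A-\frac{\pi^m}{2(1-2\eta)\ell^2}\int b\,u\,dv+\mathcal E,
\end{equation}
where
$$\mathcal E=C\rcal+o(1)\rcal'+C_\eta\,\ell^{-2}\int_{\Si^{[3\ell]}}u^+dV .$$

We claim that $\Prob\{\mathcal E>\eta\ell A\}\le e^{-\ell^3A}$ if $K$ is large, depending on $\eta$. By Lemma \ref{tile}, $\sigma(S^{[r]})\le CK^{-2}A$. So \eqref{crude} gives
$$\Prob\{C\rcal>\eta\ell A/3\}\le\exp\big(-(c\eta K^2-CK)\ell^3A\big).$$
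Each of the other two terms exceeds $\eta\ell A/3$ with probability smaller than $e^{-\la\ell^3A}$, for any fixed $\la$. This follows from \eqref{crude} with $r=\ell$ and from \eqref{plus}, respectively. The claim is proved.

If $X>\ell A/\pi$ and $\mathcal E\le\eta\ell A$, then \eqref{key} forces
$$-\int b\,u\,dv\ge(4-C\eta)\pi^{-m}\ell^3A .$$
By Lemma \ref{dpp}(ii) with $\beta=1-\eta$, and by \eqref{dual}, this event has probability at most
$$\exp\Big(-\big(\tfrac83-C\eta-O_\eta(1/K)-o(1)\big)\pi^{-m}\ell^3A\Big).$$
Note that $\frac83\pi^{-m}<1$. Letting $N\to\infty$, then $K\to\infty$, then $\eta\to0$, we obtain the upper bound in Proposition \ref{cubic}.

\subsection{Lower bound estimate}
Now $g$ is supported in $(-2\eta,-\eta)$, so $f'(0)\ge4(1-\eta)(1-2\eta)$. Since $\Delta\phi$ is bounded, we may replace $U$ by $\{t<0\}$ in each box, and the metric by the Euclidean one, to get
$$\int_U\Delta\phi\,dV=\big(f'(0)+O(K^{-2})+o(1)\big)\ell A .$$
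As $V(\Si^{[1]})\le CA$, Lemma \ref{tilt} shows that $\Prob\{X>(1-4\eta)\ell A/\pi\}\ge\frac12e^{-\lcal}$ when $K$ is large. Use \eqref{cost}, replace $\ell$ by $\ell/(1-4\eta)$, and take the limits in the same order as before. This completes the proof of Proposition \ref{cubic}.\qed

\section{Deviations up to the surface order}\label{s-surface}

In this section $U$ is Lipschitz.

\subsection{Localizing the noise}
Given a fixed $r\ge1$, let $\{p_i\}$ be a maximal $r$-separated subset of $\Si$. It has $O(A)$ points. Choose Lipschitz functions $\theta_i\ge0$, supported in $B(p_i,2r)$, with $\sum\theta_i=1$ on $\Si$ and $\theta_i+r|\nabla\theta_i|\le C$, where $C$ does not depend on $r$.

\begin{lem}\label{local}
For each $\la\ge1$ there are constants $r,k_1,c,C$ with the following property. Let $\Theta_i$ be functions with $|\Theta_i|\le1$ and $r|\nabla\Theta_i|\le1$, and let $D_i\supset B(p_i,k)$ with $k\ge k_1$. Put $Y_i=Y(\theta_i\Theta_i,s)$ and $Y_i'=Y(\theta_i\Theta_i,s^{D_i})$. Then for every set $\mathcal S$ of indices,
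\begin{align}
\E\exp\Big(8\la\sum_{i\in\mathcal S}|Y_i'|\Big)&\le C^{\#\mathcal S},\label{loc1}\\
\E\exp\Big(\la\sum_{i\in\mathcal S}|Y_i-Y'_i|\Big)&\le(1+Ce^{-ck})^{\#\mathcal S}.\label{loc2}
\end{align}
\end{lem}

\begin{proof}
By \eqref{Ybound}, $|Y_i'|\le C\rcal_r(B(p_i,2r),s^{D_i})$. The balls $B(p_i,12r)$ have bounded overlap, uniformly in $r$. So Lemma \ref{logint} gives \eqref{loc1} when $r^2$ is a large multiple of $\la$ and $k_1=12r+k_0$. The case $D_i=M$ gives the same bound for the $Y_i$.

For $s'=s^{D_i}$ we have the pointwise estimate
$$\Big|\frac{\nabla s}s-\frac{\nabla s'}{s'}\Big|\le|\nabla(s-s')|\big(1+|s'|^{-3/2}\big)+2|\nabla s|\,|s-s'|^{1/2}\big(|s|^{-3/2}+|s'|^{-3/2}\big).$$
It follows from $|\frac1a-\frac1b|\le2|a-b|^{1/2}\min(|a|,|b|)^{-3/2}$.

Suppose first that the balls $B(p_i,2r)$, $i\in\mathcal S$, are $k_0$-separated. Choose a point $z_i$ in each, and multiply the above estimates at the points $z_i$. Bounding each gradient by the sum of its components, we get at most $C^{\#\mathcal S}$ terms. In each term, every index $i$ contributes at most one negative power, and exactly one factor $|s-s'|^{1/2}$ or one component of $\nabla(s-s')$. Apply H\"older's inequality, with exponent $\frac54$ on the product of the negative powers; note that $\frac54\cdot\frac32<2$. By Lemma \ref{cov} and \eqref{gauss}, each term has expectation at most $(Ce^{-ck})^{\#\mathcal S}$. Since $du=2\operatorname{Re}(\nabla s/s)$, integration over the points $z_i\in\Si$ gives
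$$\E\prod_{i\in\mathcal S}|Y_i-Y_i'|\le(Ce^{-ck})^{\#\mathcal S}.$$
All indices can be split into a bounded number $q$ of classes with this separation property. Hence, for arbitrary $\mathcal S$ and with new constants,
$$\E\prod_{i\in\mathcal S}|Y_i-Y_i'|^{1/q}\le(Ce^{-ck})^{\#\mathcal S}.$$

Finally, $e^{\la x}\le1+Cx^{1/(2q)}e^{2\la x}$ for $x\ge0$. Apply this to each $x=|Y_i-Y_i'|$ and expand the product. By the Cauchy--Schwarz inequality, the last display and \eqref{loc1}, the term indexed by $\mathcal S'\subset\mathcal S$ has expectation at most $(Ce^{-ck})^{\#\mathcal S'}$. Summing over $\mathcal S'$ gives \eqref{loc2}.
\end{proof}

\subsection{The Gaussian range}
We use the following bound of F\'eray, M\'eliot and Nikeghbali \cite[Theorem 9.1.7]{FMN}. Suppose $n$ random variables are bounded by $k$ and have a dependency graph with degrees less than $G$; that is, disjoint subfamilies joined by no edge are independent. Then the $j$-th cumulant of their sum has modulus at most
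\begin{equation}\label{cum}
2^{j-1}j^{j-2}\,n\,G^{j-1}k^j .
\end{equation}

\begin{prop}\label{small}
There are $\la_0,C,N_0>0$ such that for $N\ge N_0$ and $|\la|\le\la_0$, we have $\var X\le CA$ and
$$\Big|\log\E e^{\la(X-\E X)}-\tfrac12\la^2\var X\Big|\le C|\la|^{5/2}A .$$
\end{prop}

\begin{proof}
We use Lemma \ref{local} with its parameter equal to $1$ and with $\Theta_i=1$. For integers $j\ge k_1$ put $Y_i^j=Y(\theta_i,s^{B(p_i,j)})$. For $\la\ne0$, set
$$k=\lceil\log^2|\la|\rceil,\qquad Z_i=Y_i^k\,1_{\{|Y_i^k|\le k\}},\qquad Z=\sum Z_i,\qquad R=X-Z.$$
Since $e^{|Y_i^k-Z_i|}\le1+e^{-k}e^{2|Y^k_i|}$, expanding the product and using \eqref{loc1} gives $\log\E\exp(\sum|Y_i^k-Z_i|)\le CAe^{-k}$. Combining this with \eqref{loc2} and Jensen's inequality, we get
\begin{equation}\label{R}
\log\E e^{|R-\E R|/2}\le CAe^{-ck}.
\end{equation}

Next, \eqref{loc2} for a single index gives $\E|Y_i^{j+1}-Y_i^j|^2\le Ce^{-cj}$. Each of these differences is independent of all but $Cj^{2m}$ of the others. So their sum over $i$ has variance at most $CAj^{2m}e^{-cj}$. In the same way, $\var\sum(Y_i^k-Z_i)\le CAk^{2m}e^{-ck}$. For large $j$ we have $Y_i^j=Y_i$, so telescoping gives $\var R\le CAe^{-ck}$. Telescoping from a fixed $j$ gives $\var X\le CA$. Hence
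$$|\var Z-\var X|\le CAe^{-ck}.$$

The variables $Z_i$ have a dependency graph with degrees $O(k^{2m})$. Since $|\la|k^{2m+1}$ is small, we may sum the cumulant series using \eqref{cum}. For $|\la'|\le2|\la|$ this gives
$$\Big|\log\E e^{\la'(Z-\E Z)}-\tfrac12\la'^2\var Z\Big|\le CAk^{4m+3}|\la|^3 .$$
To pass from $Z$ to $X=Z+R$, apply H\"older's inequality in both directions, with exponents $q=1/(2|\la|)$ and $p=q/(q-1)=1+O(|\la|)$, and use \eqref{R}. Since $e^{-ck}=O(|\la|^3)$, all the errors are $O(|\la|^{5/2}A)$.
\end{proof}

\subsection{The universal rate function}

\begin{prop}\label{ldp}
There is a finite even convex function $\Lambda$, depending only on $m$, such that $A^{-1}\log\E e^{\la X}\to\Lambda(\la)$ for all real $\la$. The function $I_m(x)=\sup_\la(\la x-\Lambda(\la))$ is finite, and
$$A^{-1}\log\Prob\{X>xA\}\to-I_m(x)\qquad(x>0).$$
\end{prop}

\begin{proof}
\emph{Step 1: independent boxes.} Fix a large $a$, put $k=\sqrt a$, and take the boxes of Lemma \ref{tile}. Let $\Theta^j$ be the function
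$$\Theta_a(z)=\min\big(1,(a/2-2k-\|z\|_\infty)^+/2k\big)$$
in the $j$-th box, where $\|z\|_\infty$ is the largest modulus of the real coordinates. The variables $W_j=Y(\Theta^j,s^{Q^j})$ are independent. Put $W=\sum W_j$ and $\Theta^0=1-\sum\Theta^j$. Then
$$X-W=Y(\Theta^0,s)+\sum_j\big[Y(\Theta^j,s)-W_j\big].$$

Fix $\la\ge1$, and take $r$ from Lemma \ref{local} for the parameter $2\la$. If $a$ is large, each ball $B(p_i,2r)$ meets the support of at most one $\Theta^j$, and in that case $B(p_i,k)\subset Q^j$. So \eqref{loc2}, with $\Theta_i=\Theta^j$ and $D_i=Q^j$, bounds the sum over $j$. By Lemma \ref{tile}, only $C_\la A/k+o(A)$ of the balls meet $\Si\cap\supp\Theta^0$, so \eqref{loc1} bounds $Y(\Theta^0,s)$. Therefore
\begin{equation}\label{approx}
\lim_{a\to\infty}\ \limsup_{N\to\infty}\ A^{-1}\log\E e^{\la|X-W|}=0\qquad\text{for every }\la>0.
\end{equation}

\emph{Step 2: the limit in one box.} In the frame of the $j$-th chart, the covariance of $s^{Q^j}$ converges locally uniformly to
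$$\pi^{-m}\int_{Q_a}e^{z\cdot\bar x+x\cdot\bar w-|x|^2}dx .$$
So $s^{Q^j}$ converges in law, locally uniformly with its derivatives, to the Gaussian entire function $f_a$ with this covariance. We claim that $W_j$ converges in law, uniformly in $j$, to
$$W^a=\frac1{4\pi}\int_{\{t=0\}}\Theta_a\;\d_t\log\big(|f_a|^2e^{-|z|^2}\big)\,dy .$$
By \eqref{reg}, replacing $u$ by $u_\ep$ changes $W_j$ and $W^a$ by $O(\ep^{1/4})$ in $L^1$, uniformly in $N$. The regularized flux equals $\frac1{4\pi}\int_U\operatorname{div}(\Theta_a\nabla u_\ep)\,dV$. This converges in law because $1_U\to1_{\{t<0\}}$ in the box. The claim follows.

The law of $W^a$ depends only on $m$ and $a$. It is symmetric, as one sees from the map $z\mapsto-z$. Put $\Lambda_a(\la)=a^{1-2m}\log\E e^{\la W^a}$. Given a bounded interval of $\la$, \eqref{loc1} provides uniform integrability for all large $a$. So $\Lambda_a$ is finite and smooth on that interval, and
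$$A^{-1}\log\E e^{\la W}\to\Lambda_a(\la)\qquad(N\to\infty).$$

\emph{Step 3: the free energy.} By \eqref{allmom}, the convex functions $G_N(\la)=A^{-1}\log\E e^{\la X}$ are locally uniformly bounded, hence equicontinuous. For $p>1$, H\"older's inequality and \eqref{approx} give
$$p\limsup_NG_N(\la/p)\le\liminf_a\Lambda_a(\la)\le\limsup_a\Lambda_a(\la)\le p^{-1}\liminf_NG_N(p\la).$$
Letting $p\to1$, we see that $G_N$ and $\Lambda_a$ converge to the same function $\Lambda$, which is therefore even and universal. By convexity, the convergence is locally uniform.

Proposition \ref{cubic} implies that $\liminf_NA^{-1}\log\Prob\{X>xA\}\ge-2\kappa_mx^3$ for all large $x$, since otherwise a diagonal sequence would contradict it. Hence $\Lambda(\la)\ge\la x-2\kappa_mx^3$ for all large $x$ and $\la>0$. So $\Lambda$ is superlinear, and $I_m$ is finite and continuous.

\emph{Step 4: the probabilities.} The upper bound is Chebyshev's inequality. For the lower bound, fix $\ep>0$, put $x'=x+2\ep$, and choose $\la_1>0$ with $\Lambda(\la_1)>\la_1x'$. For large $a$ we have $\Lambda_a'(0)=0$ and $\Lambda_a'(\la_1)>x'$. So $\Lambda_a'(\la_a)=x'$ for some $\la_a\in(0,\la_1)$.

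Tilt the probability by $e^{\la_aW}$. The $W_j$ remain independent and have bounded variances, so $W/A\to x'$ in the tilted probability. Cram\'er's argument therefore gives
$$\liminf_NA^{-1}\log\Prob\{W>(x+\ep)A\}\ge\Lambda_a(\la_a)-\la_ax'\ge-I_m(x')-\sup_{[0,\la_1]}|\Lambda_a-\Lambda| .$$
By \eqref{approx}, $\limsup_NA^{-1}\log\Prob\{|X-W|>\ep A\}\to-\infty$ as $a\to\infty$. Let $a\to\infty$ and then $\ep\to0$.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{main}}
Put $x_N=\sqrt N\de_N/|\d U|$. The event $D^U_N>\de_N$ is the event $X-\E X>x_NA$. The hypotheses say that $x_N^2A\to\infty$ and $x_N=o(\sqrt N)$. By \eqref{mean}, $\E X=o(A)$. Replacing $U$ by $M\sm\overline U$ changes the sign of $X$ almost surely, so it suffices to treat the upper tail.

We first determine the behavior of $I_m$. By Propositions \ref{small} and \ref{ldp}, every limit point $\nu$ of $\var X/A$ satisfies
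$$|\Lambda(\la)-\tfrac12\nu\la^2|\le C|\la|^{5/2}\qquad(|\la|\le\la_0).$$
Thus $\var X/A$ converges, and its limit depends only on $m$. For smoothly bounded domains, \cite[Theorem 1.4]{SZvar} states that
$$\var\vol_{2m-2}(Z_{s_N}\cap U)\sim\nu_m|\d U|N^{3/2-m}$$
in the undilated metric, which means that $\var X\sim\nu_mA$. So $\nu=\nu_m$ for all Lipschitz $U$. It follows that $\Lambda(\la)\sim\frac12\nu_m\la^2$ and $I_m(x)\sim x^2/2\nu_m$ near zero.

Proposition \ref{cubic} with $\ell=\pi x_N$ says that
\begin{equation}\label{third}
\log\Prob\{X>x_NA\}\sim-\kappa_mx_N^3A\qquad(x_N\to\infty,\ x_N=o(\sqrt N)).
\end{equation}
Given $x_j\to\infty$, choose $N_j$ so large that $x_j=o(\sqrt{N_j})$ and the limit in Proposition \ref{ldp} at $x_j$ is attained to within $1$. Comparing with \eqref{third} gives $I_m(x_j)\sim\kappa_mx_j^3$.

It remains to prove that $\log\Prob\{X-\E X>x_NA\}\sim-AI_m(x_N)$. Passing to a subsequence, we may assume that $x_N\to x\in[0,\infty]$. If $x=\infty$, use \eqref{third}. If $0<x<\infty$, use Proposition \ref{ldp} and the continuity of $I_m$. If $x=0$, then Proposition \ref{small} gives
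$$\frac1{x_N^2A}\log\E e^{\tau x_N(X-\E X)}\to\tfrac12\nu_m\tau^2\qquad(\tau\in\R).$$
The G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} then yields $\log\Prob\{X-\E X>x_NA\}\sim-x_N^2A/2\nu_m$.\qed

\subsection{Proof of the corollaries}
Corollary \ref{dim1} is the case $m=1$, $\de_N=N^{\alpha-1}$.

Theorem \ref{main} holds for every admissible sequence. Hence, given $\ep>0$, there are $T,\de_0,N_0$ such that the ratio of its two sides lies in $[1-\ep,1+\ep]$ whenever $N\ge N_0$ and $TN^{-m/2-1/4}\le\de\le\de_0$. This proves Corollary \ref{const}(a). Since $I_m(x)\asymp x^2+|x|^3$, it also proves (b) in this range of $\de$.

For smaller $\de$ the exponents in (b) are bounded. The upper bound is then trivial if $c$ is small, and the lower bound follows by monotonicity in $\de$. For larger $\de$ the upper bound follows by monotonicity, because $|D^U_N|\le\frac m\pi\vol_{2m}(M)$ in the undilated metric.\qed

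\subsection{Proof of Theorem \ref{rough}}
Put $\ell=\rho\sqrt N$, so that $V(\Si^{[\ell]})=N^mw(\rho)$. By \eqref{sandwich} and Lemma \ref{logint},
$$\log\E e^{c\ell^2|X|}\le C\ell^2V(\Si^{[\ell]})\qquad(1\le\ell\le c\sqrt N).$$
In particular $|\E X|\le CV(\Si^{[\ell]})$. The upper bound now follows from Chebyshev's inequality.

Assume next the corkscrew condition. It suffices to prove the lower bound along all sequences with $\ell\to\infty$ and $\ell=o(\sqrt N)$, with constants independent of the sequence. Take a maximal $r$-separated subset of $\Si$, where $r\le c\sqrt N$, and a corkscrew ball within distance $r/2$ of each of its points. The concentric halves of these balls lie in $\Si^{[r]}\sm\Si^{[\alpha r/4]}$. This shows that $V(\Si^{[\alpha r/4]})\le(1-c)V(\Si^{[r]})$. Iterating, we find that $\Si$ has measure zero and that
\begin{equation}\label{porous}
V(\Si^{[1]})=o\big(V(\Si^{[\ell]})\big).
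\end{equation}

Let $\mathcal G$ be the set of measurable functions $g:Q_1\to[0,1]$ which equal $1$ on some ball of radius $\alpha/8$ in $Q_1$ and $0$ on another. It is weak-$*$ compact. By the maximum principle, no $g\in\mathcal G$ is subharmonic. So for each $g$ there is $F\in C_c^\infty(Q_1)$ with $F\le0$ and $\int g\Delta F>0$. By compactness, there are finitely many such $F$ and a constant $c>0$ such that each $g\in\mathcal G$ satisfies $\int g\Delta F\ge c$ for one of them. Multiplying by a small constant, we may assume that their complex Hessians have norm at most $\frac12$.

Choose $J\asymp\ell^{-2m}V(\Si^{[\ell]})$ disjoint boxes of side $\ell$ centered on $\Si$. In each box the function $1_U(\ell z)$ belongs to $\mathcal G$, and we use the corresponding $F$ to define a box weight $\phi$. Then
$$\int_U\Delta\phi\,dV\ge cV(\Si^{[\ell]}),\qquad\lcal\le C\ell^2V(\Si^{[\ell]}),$$
where the second inequality comes from \eqref{L} and Lemma \ref{berg}. Lemma \ref{tilt}, \eqref{porous} and the bound $|\E X|\le CV(\Si^{[1]})$ now give
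$$\Prob\big\{X-\E X>cV(\Si^{[\ell]})\big\}\ge e^{-C\ell^2V(\Si^{[\ell]})}.$$
This is the required bound for the upper tail. The set $M\sm\overline U$ has the same boundary and also satisfies the corkscrew condition, which gives the bound for the lower tail.\qed

\end{document}
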